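\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Bourgain--Brezis selections in the full critical range]{Bourgain--Brezis selections for Hodge systems in the full critical range}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine all critical Besov and Triebel--Lizorkin spaces in which the Bourgain--Brezis problem for Hodge systems is solvable. If $1\leq l\leq n-1$, $0<p<\infty$ and $0<q\leq\infty$, every $l$-form in $\dot B^{n/p}_{p,q}$ or $\dot F^{n/p}_{p,q}$ differs by a closed form from a bounded form in the same space. For $p=\infty$, this holds only when the space embeds into $L^\infty$. The proof is constructive and applies to every constant rank system whose kernels span the underlying vector space. Away from the Besov endpoint $q=\infty$, the selection is given by a closed formula. We also treat the critical Lorentz--Sobolev spaces, including those built on weak $L^p$. In the critical Besov--Morrey scale, we show that selections exist exactly when the Morrey dimension is smaller than the form degree.
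\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{sec:intro}

For $n\geq2$ and $f\in L^n(\R^n)$, the equation $\operatorname{div}u=f$ has solutions in $\dot W^{1,n}$, a space that narrowly fails to embed into $L^\infty$. Bourgain and Brezis \cite{BB03} discovered that one of these solutions is always bounded, and in \cite{BB07} they proved the same for the exterior derivative. To state their result, let $1\leq l\leq n-1$ and write $Y\Lambda^l$ for the $l$-forms with coefficients in a function space $Y$. They showed that
\begin{equation}\label{eq:BB}
d\big[Y\Lambda^l\big]=d\big[(Y\cap L^\infty)\Lambda^l\big]
\end{equation}
for $Y=\dot W^{1,n}$, and asked whether this remains true for the other critical Sobolev spaces $\dot W^{n/p,p}=\dot F^{n/p}_{p,2}$. The question makes sense throughout the critical Besov and Triebel--Lizorkin scales. It is trivial for $\dot B^{n/p}_{p,q}$ with $q\leq1$ and for $\dot F^{n/p}_{p,q}$ with $p\leq1$, since these spaces embed into $L^\infty$.

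Two methods have been used. The approximation method of Bourgain and Brezis was extended in \cite{BMR,BRWY}, and requires $n<p+l$. The dual method was developed for $p=2$ by Maz'ya \cite{Maz07,Maz10}. Ars\'enio \cite{Ars1} combined it with a trace-free Beurling--Ahlfors transform and reached every form degree when $p'$ is an even integer, for suitable $q$. Techniques from Stolyarov's proof of Maz'ya's $\Phi$-inequalities \cite{Sto24} then removed the arithmetic restrictions, in works of Dai, Deng, Shi, Wu and Yang \cite{DDSWY} and of Ars\'enio \cite{Ars2}. To our knowledge, the nontrivial cases established so far are contained in the next statement.

\begin{thm}[\cite{Ars2,BRWY,DDSWY}]\label{thm:known}
Let $n\geq2$ and $1\leq l\leq n-1$. The identity \eqref{eq:BB} holds for
\begin{enumerate}
\item $\dot F^{n/p}_{p,q}$, if $1<p,q<\infty$ and $n<p+l$ \cite{BRWY};
\item $\dot F^{n/p}_{p,2}$, if $1<p<\infty$ \cite{DDSWY};
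\item $\dot F^{n/p}_{p,q}$, if $1<p\leq q\leq2$, and $\dot B^{n/p}_{p,q}$, if $1\leq q\leq p\leq2$ \cite{Ars2}.
\end{enumerate}
\end{thm}

Thus the Sobolev question is settled, but much of the two scales is not. For instance, Theorem~\ref{thm:known} contains no Besov space with $q>p$, and for $p>2$ it contains only Besov spaces with $q=p$. Interpolation methods give further results, either with a loss in $q$ or in spaces of a different kind; see \cite{Cur} and the references there. Our main result gives the complete answer.

\begin{thm}[The full range]\label{thm:main}
Let $n\geq2$, $1\leq l\leq n-1$ and $0<p,q\leq\infty$.
\begin{enumerate}
\item The identity \eqref{eq:BB} holds for $Y=\dot F^{n/p}_{p,q}$ if and only if $p<\infty$.
\item It holds for $Y=\dot B^{n/p}_{p,q}$ if and only if $p<\infty$ or $q\leq1$.
\end{enumerate}
In these cases, every $v\in Y\Lambda^l$ admits $u$ with $du=dv$ and $\|u\|_{Y}+\|u\|_{L^\infty}\lesssim\|v\|_Y$.
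\end{thm}

The positive part uses very little of the Hodge structure. Let $E$ and $V$ be finite-dimensional complex inner product spaces. By a \emph{symbol} we mean a smooth map $A:\R^n\setminus\{0\}\to\mathcal L(E,V)$ that is positively homogeneous of degree zero. We call $A$ \emph{spanning} if the ranges of the maps $A(\xi)$ together span $V$. Equivalently, $\bigcap_\xi\ker A(\xi)^*=\{0\}$, which is Van Schaftingen's cocancellation condition \cite{VS13} for $A^*$. The projection onto exact forms is an example. We write $\dot W^sL^{p,q}$ for the space defined by $|D|^sv\in L^{p,q}$, where $L^{p,q}$ is the Lorentz space.

\begin{thm}[General systems]\label{thm:general}
Let $n\geq1$. Let $Y$ be $\dot B^{n/p}_{p,q}$ or $\dot F^{n/p}_{p,q}$ with $0<p<\infty$ and $0<q\leq\infty$, or $\dot W^{n/p}L^{p,q}$ with $1<p<\infty$ and $1\leq q\leq\infty$. If $A$ is a spanning symbol, every $V$-valued $v\in Y$ can be written as
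\begin{equation}\label{eq:decomposition}
v=u+A(D)z,\qquad \|u\|_{L^\infty}+\|u\|_Y+\|z\|_Y\lesssim\|v\|_Y.
\end{equation}
If $A$ is not spanning, this fails unless $Y\subset L^\infty$.
\end{thm}

Except for the Besov and Lorentz endpoints $q=\infty$, each of these spaces lies in $\dot B^{n/r}_{r,r}$ for large $r$. On that space, the decomposition is given by a formula.

\begin{thm}[An explicit selection]\label{thm:explicit}
Let $A$ be spanning, and let $\Theta$ be the Schwartz kernel defined in \eqref{eq:kernel}. For $1\leq r<\infty$ and a nonzero $v\in\dot B^{n/r}_{r,r}$, set
\begin{equation*}
d\nu=\sum_{i\in\Z}2^{in}|\Delta_iv|^r\,dx,\qquad H_j(x)=\int\frac{d\nu(y)}{1+2^j|x-y|},
\end{equation*}
and
\begin{equation*}
z(x)=\sum_{j\in\Z}\int\Theta\big(2^j(x-y)\big)\Delta_jv(y)\,\frac{d\nu(y)}{H_j(y)}.
\end{equation*}
Then $u=v-A(D)z$ has a continuous representative with
\begin{equation*}
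\|u\|_{L^\infty}\leq Cr\|v\|_{\dot B^{n/r}_{r,r}},
\end{equation*}
where $C$ is independent of $r$. Moreover, $\|u\|_X+\|z\|_X\lesssim\|v\|_X$ whenever $X$ is $\dot B^s_{p,q}$, $\dot F^s_{p,q}$ or $\dot W^sL^{p,q}$, with $s\in\R$ and $p,q$ as in Theorem~\ref{thm:general}.
\end{thm}

A single selection therefore respects all these norms at once, whether critical or not. It is necessarily nonlinear \cite{Ars1,BB03}, and the nonlinearity enters only through $\nu$.

Our last theorem locates the transition between $p<\infty$ and $p=\infty$. For $0\leq\alpha\leq n$, put
\begin{equation*}
\|f\|_{M^{p,\alpha}}=\sup_{x,\rho}\Big(\rho^{-\alpha}\int_{B(x,\rho)}|f|^p\Big)^{1/p},\qquad
\|v\|_{\dot N^\alpha_{p,q}}=\Big\|2^{j\frac{n-\alpha}p}\|\Delta_jv\|_{M^{p,\alpha}}\Big\|_{\ell^q}.
\end{equation*}
These are the critical Besov--Morrey spaces of \cite{KY}. They increase with $\alpha$, from $\dot N^0_{p,q}=\dot B^{n/p}_{p,q}$ to $\dot N^n_{p,q}=\dot B^0_{\infty,q}$.

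\begin{thm}[The Morrey threshold]\label{thm:morrey}
Let $n\geq2$, $1\leq l\leq n-1$, $1\leq p<\infty$, $1<q\leq\infty$ and $0\leq\alpha\leq n$. The identity \eqref{eq:BB} holds for $Y=\dot N^\alpha_{p,q}$ if and only if $\alpha<l$. In that case, the selection satisfies the same estimate as in Theorem~\ref{thm:main}.
\end{thm}

The idea behind Theorem~\ref{thm:explicit} is simple. A spanning symbol has in its range a bump with any prescribed value at its center. A dyadic block of $v$ can thus be cancelled at one point in each ball of the corresponding size, and we average over that point with respect to $\nu$. The error at $x$ is proportional to the fraction of $\nu$ that leaves the vicinity of $x$ when the scale is halved. These errors telescope. When $q=\infty$, the measure $\nu$ may be infinite. We then let it vary slowly with the scale, and pay for the variation by damping the partial sum already constructed.

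Several ingredients have antecedents. Controlling the distance from a point mass by the decrease of a monotone quantity is central to Stolyarov's work \cite{Sto22,Sto24}, and to \cite{Ars2,DDSWY}, where it is applied on the dual side. The damping is related to the products used in \cite{BB03,BB07}. Corrections that depend on the current partial sum go back at least to Uchiyama \cite{Uch}. The computation behind Theorem~\ref{thm:morrey} is a variant of the one in Huisken's monotonicity formula \cite{Hui}.

\medskip

Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thm:explicit} is proved in Section~\ref{sec:explicit}, and Theorem~\ref{thm:general} in Section~\ref{sec:endpoint}. Section~\ref{sec:morrey} proves Theorem~\ref{thm:morrey} and completes Theorem~\ref{thm:main}. Section~\ref{sec:consequences} draws consequences for constant rank systems, for the divergence equation with weak $L^n$ data, and for the dual estimates.

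\section{Preliminaries}\label{sec:prelim}

Implicit constants may depend on the dimension, the exponents and the symbol, but never on the functions, measures or scales involved.

\subsection{Homogeneous functional spaces}

Let $\mathscr S_0$ be the space of Schwartz functions with all moments zero. We work in $\mathscr S_0'$, that is, modulo polynomials, and say that a class lies in $L^\infty$ if it has a bounded representative. The spectrum of a function is the support of its Fourier transform $\widehat f(\xi)=\int e^{-ix\cdot\xi}f(x)\,dx$.

Fix a radial $\varphi\geq0$ in $C_c^\infty(\{\frac12<|\xi|<2\})$ with $\sum_j\varphi(2^{-j}\xi)=1$ for $\xi\neq0$. Set $\Delta_j=\varphi(2^{-j}D)$ and $v_j=\Delta_jv$. Then
\begin{equation*}
\|v\|_{\dot B^s_{p,q}}=\|2^{js}v_j\|_{\ell^qL^p},\qquad
\|v\|_{\dot F^s_{p,q}}=\|2^{js}v_j\|_{L^p\ell^q}\quad(p<\infty).
\end{equation*}
As in \cite{FJ}, $\dot F^0_{\infty,\infty}=\dot B^0_{\infty,\infty}$, and for $q<\infty$ the quasi-norm of $\dot F^0_{\infty,q}$ is the supremum over dyadic cubes $Q$ of $(|Q|^{-1}\int_Q\sum_{2^j\ell(Q)\geq1}|v_j|^q)^{1/q}$.

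We use the Sobolev embeddings \cite{Jaw,Tri}
\begin{equation}\label{eq:embed}
\dot B^{n/p}_{p,q}\subset\dot B^{n/r}_{r,r}\quad(r\geq\max\{p,q\}),\qquad
\dot F^{n/p}_{p,q}\subset\dot B^{n/r}_{r,r}\quad(r>p),
\end{equation}
and, for $1<p_0<p<p_1<\infty$ and $1\leq q\leq\infty$,
\begin{equation}\label{eq:lorentz}
\dot B^{n/p_0}_{p_0,q}\subset\dot W^{n/p}L^{p,q}\subset\dot B^{n/p_1}_{p_1,q}.
\end{equation}
The latter follows by real interpolation \cite{BL} from Bernstein's inequalities $\dot B^{n/p_0-n/\rho}_{p_0,1}\subset L^\rho\subset\dot B^{n/p_1-n/\rho}_{p_1,\infty}$, for $\rho$ near $p$.

All our critical spaces lie in $\dot B^0_{\infty,\infty}$, so the blocks $v_j$ are uniformly bounded. A series of uniformly bounded functions with spectra in $\{2^{j-1}\leq|\xi|\leq2^{j+1}\}$ converges in $\mathscr S_0'$. If the partial sums of a series converging in $\mathscr S_0'$ are bounded in $L^\infty$, then its sum lies in $L^\infty$ with the same bound, by weak-star compactness.

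\subsection{Moderate functions and subordination}

A function $m:\R^n\to[0,\infty)$ is \emph{$(j,a)$-moderate} if
\begin{equation*}
m(x)\leq(1+2^j|x-y|)^am(y)\qquad\text{for all }x,y.
\end{equation*}
It is then locally Lipschitz, with $|\nabla m|\leq a2^jm$ almost everywhere. Given $N\geq1$, put
\begin{equation*}
\omega_j(x)=(1+2^j|x|)^{-N}.
\end{equation*}
If $\nu$ is a nonzero finite positive measure, then $\omega_j*\nu$ and its reciprocal are $(j,N)$-moderate. Both $v_j$ and $2^{-j}\nabla v_j$ are convolutions of $v_j$ with rescaled Schwartz kernels. H\"older's inequality therefore gives, for $r\geq1$,
\begin{equation}\label{eq:holder}
|v_j|+2^{-j}|\nabla v_j|\leq C\big(2^{jn}\,\omega_j*|v_j|^r\big)^{1/r},
\end{equation}
with $C$ independent of $r$.

The Peetre maximal function
\begin{equation*}
\mathcal M_j^av(x)=\sup_y\frac{|v_j(y)|}{(1+2^j|x-y|)^a}
\end{equation*}
is $(j,a)$-moderate, and $|v_j|+2^{-j}|\nabla v_j|\lesssim\mathcal M_j^av$. Peetre's inequalities \cite[Chapter~1]{Tri} state that $\|\mathcal M^a_jv\|_{L^p}\lesssim\|v_j\|_{L^p}$ if $a>n/p$, and that $\|2^{js}\mathcal M_j^av\|_{L^p\ell^q}\lesssim\|v\|_{\dot F^s_{p,q}}$ if $p<\infty$ and $a>n/\min\{p,q\}$. For $q=2$, the second inequality and the Littlewood--Paley theorem extend from $L^p$, $1<p<\infty$, to Lorentz spaces by real interpolation.

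We write $z\prec v$ if, for every $a>0$,
\begin{equation*}
|\Delta_kz|\leq C_a\sum_{|j-k|\leq1}\mathcal M^a_jv\qquad(k\in\Z),
\end{equation*}
with constants independent of $v$. The preceding facts give
\begin{equation}\label{eq:subordination}
z\prec v\quad\Longrightarrow\quad\|z\|_X\lesssim\|v\|_X
\end{equation}
for every space $X$ in Theorem~\ref{thm:explicit}. In particular, $A(D)$ is bounded on these spaces, since $A(D)z\prec z$.

\subsection{Differential forms}

Let $\eps_a$ and $\iota_a$ denote exterior and interior multiplication by the $a$th coordinate vector. They are adjoint to each other, and $d=\sum_a\eps_a\partial_a$. For $\zeta\in\Lambda^l$ and $\xi\in\R^n$,
\begin{equation}\label{eq:forms}
|\iota_\xi\zeta|\leq|\xi||\zeta|,\qquad\sum_a|\iota_a\zeta|^2=l|\zeta|^2.
\end{equation}
The Hodge projection $P=dd^*|D|^{-2}$ satisfies $dP=0$. The range of $P(\xi)$ is $\xi\wedge\Lambda^{l-1}$, which contains $dx_I$ when $\xi=e_i$ and $i\in I$. Hence $P$ is spanning for $l\geq1$.

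\section{The explicit selection}\label{sec:explicit}

\subsection{Cancellation at one scale}

Let $A$ be spanning. The matrix
\begin{equation*}
G=(2\pi)^{-n}\int\varphi(\xi)A(\xi)A(\xi)^*\,d\xi
\end{equation*}
is positive definite. Indeed, if $\langle Ge,e\rangle=0$, then $A(\xi)^*e=0$ on a sphere, hence for all $\xi\neq0$, and so $e=0$. Define matrix-valued Schwartz kernels by
\begin{equation}\label{eq:kernel}
\widehat\Theta(\xi)=\varphi(\xi)A(\xi)^*G^{-1},\qquad\Psi=A(D)\Theta.
\end{equation}
By Fourier inversion,
\begin{equation*}
\Psi(0)=\Id.
\end{equation*}
For $A=P$, the matrix $G$ is a multiple of the identity, because the spherical mean of $P$ is $\frac ln\Id$. This is the normalization behind the trace-free transform of \cite{Ars1}.

For a Schwartz kernel $\Xi$, a nonzero finite positive measure $\nu$, and a bounded continuous $V$-valued function $f$, set
\begin{equation*}
\Xi_j^\nu f(x)=\int\Xi\big(2^j(x-y)\big)f(y)\,\frac{d\nu(y)}{\omega_j*\nu(y)}.
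\end{equation*}
Since $A$ is homogeneous, $\Psi_j^\nu f=A(D)\Theta_j^\nu f$. Both $\Theta^\nu_jf$ and $\Psi^\nu_jf$ have spectrum in $\{2^{j-1}<|\xi|<2^{j+1}\}$.

\begin{lem}[One-scale cancellation]\label{lem:one}
Let $N\geq1$. The following estimates hold uniformly in $\nu$ and $j$.
\begin{enumerate}
\item If $|f|\leq m$ and $m$ is $(j,a)$-moderate, then $|\Theta_j^\nu f|+\sum_k|\Delta_k\Theta_j^\nu f|\lesssim m$.
\item If $f$ is locally Lipschitz, $|f|+2^{-j}|\nabla f|\leq m$, and $m$ is $(j,N)$-moderate, then
\begin{equation*}
|f-\Psi_j^\nu f|\leq C_0\,m\Big(1-\frac{\omega_{j+1}*\nu}{\omega_j*\nu}\Big),
\end{equation*}
where $C_0$ depends only on $\Psi$ and $N$.
\end{enumerate}
\end{lem}

\begin{proof}
By scaling, assume $j=0$. Write $H=\omega_0*\nu$ and $t=|x-y|$. If $|f|\leq m$ and $m$ is $(0,a)$-moderate, then for any Schwartz kernel $\Xi$,
\begin{equation}\label{eq:tail}
\frac{H(x)}{H(y)}|\Xi(x-y)f(y)|\leq(1+t)^{N+a}|\Xi(x-y)|\,m(x)\lesssim\omega_0(x-y)m(x).
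\end{equation}
Integrating against $d\nu(y)$ gives $|\Xi_0^\nu f|\lesssim m$. We apply this to $\Theta$ and to the kernels $\Delta_k\Theta$, which vanish for $|k|\geq2$, and obtain (1).

For (2), the definition of $H$ gives
\begin{equation*}
H(x)\big(f-\Psi_0^\nu f\big)(x)=\int\Big[\omega_0(x-y)f(x)-\frac{H(x)}{H(y)}\Psi(x-y)f(y)\Big]d\nu(y).
\end{equation*}
If $t\leq1$, then $\omega_0(x-y)$ and $H(x)/H(y)$ are $1+O(t)$, while $\Psi(x-y)=\Id+O(t)$ and $f(y)=f(x)+O(tm(x))$. The bracket is therefore $O(tm(x))$. If $t\geq1$, it is $O(\omega_0(x-y)m(x))$ by \eqref{eq:tail}. In both cases it is bounded by a constant times $\min\{1,t\}\omega_0(x-y)m(x)$. Finally, since $N\geq1$,
\begin{equation*}
(\omega_0-\omega_1)(x-y)\geq\Big(1-\frac{1+t}{1+2t}\Big)\omega_0(x-y)\geq\frac13\min\{1,t\}\,\omega_0(x-y).
\end{equation*}
Hence $H|f-\Psi_0^\nu f|\lesssim m\,(\omega_0-\omega_1)*\nu$, as claimed.
\end{proof}

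\subsection{Summation over scales}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Take $N=1$, so that $H_j=\omega_j*\nu$ and $z=\sum_j\Theta_j^\nu v_j$. The total mass of $\nu$ is $\|v\|^r_{\dot B^{n/r}_{r,r}}$. By Lemma~\ref{lem:one}(1) with $m=\mathcal M^a_jv$, the series converges in $\mathscr S_0'$ and $z\prec v$. The estimates in $X$ follow from \eqref{eq:subordination}.

The function $h_j=H_j^{1/r}$ is $(j,1)$-moderate and decreases with $j$. By \eqref{eq:holder}, $|v_j|+2^{-j}|\nabla v_j|\leq Ch_j$. Lemma~\ref{lem:one}(2) thus gives
\begin{equation*}
|v_j-\Psi_j^\nu v_j|\leq Ch_j\Big(1-\Big(\frac{h_{j+1}}{h_j}\Big)^r\Big)\leq Cr\,(h_j-h_{j+1}).
\end{equation*}
As $j\to-\infty$, $h_j$ tends to the constant $\|v\|_{\dot B^{n/r}_{r,r}}$. As $j\to+\infty$, it tends to $0$, because $\nu$ has no atoms. Both limits are locally uniform by Dini's theorem. The series $\sum_j(v_j-\Psi_j^\nu v_j)$ therefore converges locally uniformly, with partial sums bounded by $Cr\|v\|_{\dot B^{n/r}_{r,r}}$. Its sum represents $v-A(D)z$.
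\end{proof}

\section{The endpoint \texorpdfstring{$q=\infty$}{q=infinity}}\label{sec:endpoint}

We keep a spanning symbol $A$ and the kernels \eqref{eq:kernel}.

\subsection{A damped recursion}

We now use a different measure $\nu_j$ at each scale. A second measure $\pi_j$ records how much $\nu_j$ is allowed to grow.

\begin{prop}\label{prop:damped}
Given $r,N\geq1$, there are constants $\epsilon_0\in(0,1]$ and $K>0$ with the following property. Let $\nu_j\neq0$ and $\pi_j$, $j\in\Z$, be finite positive measures such that
\begin{equation*}
\nu_{j+1}\leq\nu_j+\pi_j,\qquad\pi_j\leq\epsilon_0\nu_j,
\end{equation*}
and put
\begin{equation*}
H_j=\omega_j*\nu_j,\qquad h_j=H_j^{1/r},\qquad g_j=h_j\frac{\omega_j*\pi_j}{H_j}.
\end{equation*}
If $|v_j|+2^{-j}|\nabla v_j|\leq h_j\leq1$ for all $j$, then there are continuous functions $U_j$ with $|U_j|\leq2K$ and
\begin{equation}\label{eq:recursion}
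U_{j+1}=U_j+v_j-\Psi_j^{\nu_j}(v_j+g_jU_j)\qquad(j\in\Z).
\end{equation}
\end{prop}

\begin{proof}
The function $g_j$ is $(j,2N)$-moderate, and $g_j\leq\epsilon_0h_j\leq1$. Let $\delta_j=1-(\omega_{j+1}*\nu_j)/H_j$. Since $\omega_{j+1}\leq\omega_j$, we have $H_{j+1}\leq H_j(1-\delta_j+g_j/h_j)$. The inequality $(1+s)^{1/r}\leq1+s/r$, valid for $s\geq-1$, then gives
\begin{equation}\label{eq:drop}
h_j\delta_j\leq r(h_j-h_{j+1})+g_j.
\end{equation}

Put $K=2C_0r$. Fix $J\in\Z$, set $U_J=0$, and define $U_j$ for $j>J$ by \eqref{eq:recursion}. The spectrum of $U_j$ lies in $\{|\xi|\leq2^j\}$. We claim that
\begin{equation}\label{eq:barrier}
|U_j|\leq K(2-h_j)\qquad(j\geq J).
\end{equation}
This is clear for $j=J$. If it holds for some $j$, Bernstein's inequality gives $|\nabla U_j|\lesssim2^jK$, and so
\begin{equation*}
|g_jU_j|+2^{-j}|\nabla(g_jU_j)|\leq C_1Kg_j\leq C_1K\epsilon_0h_j,
\end{equation*}
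where $C_1$ depends only on $n$, $N$ and $V$. Choose $\epsilon_0\leq1/(C_1K)$. Then Lemma~\ref{lem:one}(2) applies to $f_j=v_j+g_jU_j$ with $m=2h_j$. Together with \eqref{eq:drop}, it yields
\begin{equation*}
|f_j-\Psi_j^{\nu_j}f_j|\leq2C_0h_j\delta_j\leq K(h_j-h_{j+1})+Kg_j.
\end{equation*}
Since $U_{j+1}=(1-g_j)U_j+(f_j-\Psi_j^{\nu_j}f_j)$, we conclude that
\begin{align*}
|U_{j+1}|&\leq K(1-g_j)(2-h_j)+K(h_j-h_{j+1})+Kg_j\\
&=K(2-h_{j+1})-Kg_j(1-h_j)\leq K(2-h_{j+1}).
\end{align*}
This proves \eqref{eq:barrier}.

For each $j$, the functions $U_j$ obtained from different starting indices $J\leq j$ are uniformly bounded and uniformly Lipschitz. A diagonal argument gives a sequence $J\to-\infty$ along which every $U_j$ converges locally uniformly. The limits satisfy \eqref{eq:recursion} by dominated convergence.
\end{proof}

\subsection{Choice of the measures}

The damping produces a second correction. For the Lorentz endpoint, we need it to be more integrable than the datum, which we achieve by damping small coefficients more slowly.

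\begin{thm}[Endpoint decomposition]\label{thm:endpoint}
Let $0<p_0\leq p_1<\infty$, and assume that $p_0=p_1$ or $p_0>1$. Every $V$-valued $v\in\dot B^{n/p_1}_{p_1,\infty}$ can be written as $v=u+A(D)(z'+z'')$, where $z'\prec v$ and
\begin{equation*}
\|u\|_{L^\infty}+\|z''\|_{\dot B^{n/p_0}_{p_0,\infty}}\lesssim\|v\|_{\dot B^{n/p_1}_{p_1,\infty}}.
\end{equation*}
\end{thm}

\begin{proof}
Choose $\gamma>1$ and $\beta\geq0$ such that
\begin{equation*}
p_0+\beta(p_0-\gamma)=p_1.
\end{equation*}
If $p_0=p_1$, take $\beta=0$ and $\gamma=2$. Otherwise, any $\gamma\in(1,p_0)$ determines a suitable $\beta$. Next take $r=\max\{1,p_1+\beta\gamma\}$ and $N>nr/p_0$, and let $\epsilon_0$ be given by Proposition~\ref{prop:damped}.

For $i\in\Z$ and $k\in\Z^n$, let $\lambda_{ik}$ be the supremum of $|v_i|+2^{-i}|\nabla v_i|$ on the cube $2^{-i}(k+[0,1]^n)$. On that cube, $\lambda_{ik}\lesssim\mathcal M_i^av$. Peetre's inequality shows that $\sum_k\lambda_{ik}^{p_1}\lesssim\|v\|^{p_1}_{\dot B^{n/p_1}_{p_1,\infty}}$. We may assume $v\neq0$ and normalize so that
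\begin{equation*}
\sup_i\sum_k\lambda_{ik}^{p_1}=1.
\end{equation*}
It then suffices to bound the left-hand side in the statement by a constant. Omitting the indices with $\lambda_{ik}=0$, define $\epsilon_{ik}=\epsilon_0\lambda_{ik}^\beta\leq\epsilon_0$ and
\begin{equation*}
\nu_j=\sum_{i,k}\frac{\lambda_{ik}^r}{(1+\epsilon_{ik})^{|i-j|}}\,\delta_{2^{-i}k},\qquad
\pi_j=\sum_{i,k}\frac{\epsilon_{ik}\lambda_{ik}^r}{(1+\epsilon_{ik})^{|i-j|}}\,\delta_{2^{-i}k},
\end{equation*}
where $\delta_y$ is the Dirac mass at $y$. Clearly $\nu_{j+1}\leq\nu_j+\pi_j$ and $\pi_j\leq\epsilon_0\nu_j$. Let $h_j$ and $g_j$ be as in Proposition~\ref{prop:damped}. The terms with $i=j$ show that $|v_j|+2^{-j}|\nabla v_j|\lesssim h_j$.

For fixed $\theta>0$, and uniformly in $0<\epsilon\leq1$ and $m\geq0$,
\begin{equation}\label{eq:elementary}
(1+\epsilon)^{-\theta m}\leq2^{-\theta\epsilon m}\lesssim(1+\epsilon m)^{-\gamma}\leq\epsilon^{-\gamma}(1+m)^{-\gamma}.
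\end{equation}
Since $r-\beta\gamma\geq p_1$ and $\lambda_{ik}\leq1$, it follows that
\begin{equation*}
h_j^r\leq\nu_j(\R^n)\lesssim\sum_i(1+|i-j|)^{-\gamma}\sum_k\lambda_{ik}^{r-\beta\gamma}\lesssim1.
\end{equation*}

The ratio $g_j(x)/h_j(x)$ is an average of the numbers $\epsilon_{ik}$. By Jensen's inequality,
\begin{equation*}
g_j(x)^r\leq\sum_{i,k}\frac{(\epsilon_{ik}\lambda_{ik})^r}{(1+\epsilon_{ik})^{|i-j|}}\,\omega_j(x-2^{-i}k).
\end{equation*}
Raise this to the power $p_0/r\leq1$, use subadditivity, and integrate. Since $Np_0/r>n$, \eqref{eq:elementary} gives
\begin{equation}\label{eq:gbound}
2^{jn}\int g_j^{p_0}\lesssim\sum_i(1+|i-j|)^{-\gamma}\sum_k\lambda_{ik}^{p_0+\beta(p_0-\gamma)}\lesssim1.
\end{equation}

After multiplying $v$ and the measures by fixed constants, which changes the preceding bounds only by constant factors, we may apply Proposition~\ref{prop:damped}. Set
\begin{equation*}
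z'=\sum_j\Theta_j^{\nu_j}v_j,\qquad z''=\sum_j\Theta_j^{\nu_j}(g_jU_j).
\end{equation*}
By Lemma~\ref{lem:one}(1), both series converge in $\mathscr S_0'$, $z'\prec v$, and $|\Delta_kz''|\lesssim\sum_{|j-k|\leq1}g_j$. Thus \eqref{eq:gbound} bounds $z''$ in $\dot B^{n/p_0}_{p_0,\infty}$. Finally, \eqref{eq:recursion} shows that
\begin{equation*}
v-A(D)(z'+z'')=\sum_j(U_{j+1}-U_j),
\end{equation*}
and the partial sums on the right are bounded by $4K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $A$ is spanning. If $Y$ is a Triebel--Lizorkin space, or if $q<\infty$, then $Y\subset\dot B^{n/r}_{r,r}$ for some finite $r\geq1$, by \eqref{eq:embed} and \eqref{eq:lorentz}. Theorem~\ref{thm:explicit} applies.

If $Y=\dot B^{n/p}_{p,\infty}$, use Theorem~\ref{thm:endpoint} with $p_0=p_1=p$. If $Y=\dot W^{n/p}L^{p,\infty}$, use it with $1<p_0<p<p_1$. In both cases
\begin{equation*}
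\dot B^{n/p_0}_{p_0,\infty}\subset Y\subset\dot B^{n/p_1}_{p_1,\infty},
\end{equation*}
so $\|u\|_{L^\infty}+\|z''\|_Y\lesssim\|v\|_Y$. Also $\|z'\|_Y\lesssim\|v\|_Y$ by \eqref{eq:subordination}. With $z=z'+z''$, the boundedness of $A(D)$ on $Y$ gives \eqref{eq:decomposition}.

If $A$ is not spanning, choose a unit vector $e$ orthogonal to the range of every $A(\xi)$. For a scalar $f\in Y$, a decomposition $fe=u+A(D)z$ forces $f=\langle u,e\rangle$. Hence \eqref{eq:decomposition} implies $Y\subset L^\infty$.
\end{proof}

\section{The Morrey threshold and sharpness}\label{sec:morrey}

Proposition~\ref{prop:damped} allows the measures to grow only slightly from one scale to the next. For $l$-forms, growth by any factor less than $2^l$ can be absorbed. Forms are real-valued in this section.

\subsection{A monotonicity estimate}

For $t\in\R$, let
\begin{equation*}
\kappa(x)=\Big(1+\frac{|x|^2}N\Big)^{-N/2},\qquad\kappa_t(x)=\kappa(2^tx).
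\end{equation*}
Note that $\kappa_j$ is comparable to $\omega_j$, and that $|\nabla^k\kappa|\lesssim\kappa$ for each $k$.

\begin{lem}\label{lem:monotonicity}
Let $0<\beta<l$ and $1\leq p<\infty$. There are $N>n$, $c>0$ and $R\geq1$ with the following property. Let $\nu_j$ be nonzero positive measures such that $\nu_{j+1}\leq2^\beta\nu_j$ and $h_j=(\kappa_j*\nu_j)^{1/p}$ is bounded. Then there are vector fields $X_j$, with spectrum in $\{|\xi|\leq R2^j\}$, such that $2^j|X_j|+|\nabla X_j|\lesssim h_j$ and
\begin{equation}\label{eq:stress}
\sum_{a,b}\partial_aX_{j,b}\,\langle\iota_a\zeta,\iota_b\zeta\rangle\leq(h_j-h_{j+1}-ch_j)|\zeta|^2\qquad\text{for all }\zeta\in\Lambda^l.
\end{equation}
\end{lem}

\begin{proof}
Let $|\zeta|=1$. By \eqref{eq:forms}, the matrix $\Sigma=(\langle\iota_a\zeta,\iota_b\zeta\rangle)_{a,b}$ satisfies $0\leq\Sigma\leq\Id$ and $\tr\Sigma=l$. With $\tau=|x|^2/(N+|x|^2)$, one computes
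\begin{equation*}
\nabla\kappa=-(1-\tau)\kappa\,x,\qquad
\nabla^2\kappa=-(1-\tau)\kappa\Id+\Big(1+\frac2N\Big)(1-\tau)^2\kappa\,x\otimes x.
\end{equation*}
Since $(1-\tau)|x|^2=N\tau$, we obtain
\begin{equation*}
-\tr(\Sigma\nabla^2\kappa)-x\cdot\nabla\kappa\geq\big(l-(l+2)\tau+(N+2)\tau^2\big)\kappa\geq\beta'\kappa,\qquad
\beta'=l-\frac{(l+2)^2}{4(N+2)}.
\end{equation*}
Fix $N>n$ so large that $\beta'>\beta$.

For $j\leq t\leq j+1$, the function $H=2^{\beta(t-j)}\kappa_t*\nu_j$ then satisfies
\begin{equation*}
-4^{-t}\tr(\Sigma\nabla^2H)\geq\frac{\partial_tH}{\log2}+(\beta'-\beta)H.
\end{equation*}
Put $h_{j,t}=H^{1/p}$. Because $p\geq1$, we have $\nabla^2h_{j,t}\leq\frac1pH^{1/p-1}\nabla^2H$ as matrices. Hence
\begin{equation*}
-4^{-t}\tr(\Sigma\nabla^2h_{j,t})\geq\frac{\partial_th_{j,t}}{\log2}+\frac{\beta'-\beta}p\,h_{j,t}.
\end{equation*}
Moreover $h_{j,j}=h_j$, $h_{j,j+1}\geq h_{j+1}$, and $h_{j,t}$ is comparable to $h_j$. Integrating in $t$, we find that $\phi_j=\log2\int_j^{j+1}4^{-t}h_{j,t}\,dt$ satisfies
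\begin{equation*}
\tr(\Sigma\nabla^2\phi_j)\leq h_j-h_{j+1}-2ch_j
\end{equation*}
for some $c>0$ independent of $j$, $\zeta$ and the measures.

We also have $|\nabla^k\phi_j|\lesssim2^{(k-2)j}h_j$ for $k\leq3$, and $h_j$ is comparable to a $(j,N)$-moderate function. Let $\chi$ be real, smooth, radial and supported in the unit ball, with $\chi(0)=1$. Then $X_j=\chi(2^{-j}R^{-1}D)\nabla\phi_j$ satisfies
\begin{equation*}
2^j|X_j|+|\nabla X_j|\lesssim h_j,\qquad|\nabla X_j-\nabla^2\phi_j|\lesssim R^{-1}h_j,
\end{equation*}
uniformly in $R\geq1$. A large $R$ gives \eqref{eq:stress}.
\end{proof}

\subsection{Selections below the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:morrey} for $\alpha<l$]
Fix $\beta\in(\alpha,l)$, and let $N,c,R$ be given by Lemma~\ref{lem:monotonicity}. Let $v\neq0$ and $s=(n-\alpha)/p>0$. Put
\begin{equation*}
a_j=2^{js}\|v_j\|_{M^{p,\alpha}},\qquad b_j^p=\sum_i2^{-(\beta-\alpha)|i-j|}a_i^p,\qquad
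d\nu_j=C_2\sum_i2^{-\beta|i-j|}2^{in}|v_i|^p\,dx.
\end{equation*}
Then $\|b\|_{\ell^q}\lesssim\|a\|_{\ell^q}=\|v\|_{\dot N^\alpha_{p,q}}$ and $\nu_{j+1}\leq2^\beta\nu_j$. By \eqref{eq:holder}, we can fix $C_2$ so large that $h_j=(\kappa_j*\nu_j)^{1/p}$ satisfies $|v_j|\leq ch_j/2$. Every ball of radius $\rho$ has $\nu_j$-measure at most $C_2(2^j\rho)^\alpha b_j^p$. Since $N>n$, it follows that
\begin{equation}\label{eq:hmorrey}
\|h_j\|_{L^\infty}+2^{js}\|h_j\|_{M^{p,\alpha}}\lesssim b_j.
\end{equation}
By homogeneity, we may assume that $\|v\|_{\dot N^\alpha_{p,q}}$ is a fixed small constant, so that $h_j\leq\eta$ for all $j$. The number $\eta\in(0,1)$ is chosen below.

Let $X_j$ be given by the lemma. Starting from $U_J=0$, define
\begin{equation}\label{eq:transport}
U_{j+1}=U_j+v_j+W_j,\qquad W_j=d(\iota_{X_j}U_j).
\end{equation}
By induction, the spectrum of $U_j$ lies in $\{|\xi|\leq R2^j\}$. We claim that, if $\eta$ is small,
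\begin{equation}\label{eq:barrier2}
|U_j|^2\leq1-2h_j,\qquad|\nabla U_j|\leq2^j\sqrt\eta\qquad(j\geq J).
\end{equation}
Suppose this holds for $j$. We have
\begin{equation*}
W_j=\sum_{a,b}\partial_aX_{j,b}\,\eps_a\iota_bU_j+\sum_{a,b}X_{j,b}\,\eps_a\iota_b\partial_aU_j,
\end{equation*}
and the second sum is $O(\sqrt\eta\,h_j)$. Thus $|v_j+W_j|\leq Ch_j\leq C\eta$, with $C$ independent of $\eta$. Bernstein's inequality gives
\begin{equation*}
|\nabla U_{j+1}|\leq2^j\sqrt\eta+CR2^j\eta\leq2^{j+1}\sqrt\eta.
\end{equation*}
Next, we expand $|U_{j+1}|^2$ and apply \eqref{eq:stress} with $\zeta=U_j(x)$. This yields
\begin{equation*}
|U_{j+1}|^2\leq|U_j|^2\big(1+2h_j-2h_{j+1}-2ch_j\big)+ch_j+C\sqrt\eta\,h_j.
\end{equation*}
The factor in parentheses is positive for small $\eta$. Using $|U_j|^2\leq1-2h_j$, we get
\begin{equation*}
|U_{j+1}|^2\leq1-2h_{j+1}-ch_j+C\sqrt\eta\,h_j\leq1-2h_{j+1}.
\end{equation*}
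This proves \eqref{eq:barrier2}. For fixed $j$, all derivatives of $U_j$ are bounded uniformly in $J$. Letting $J\to-\infty$ along a diagonal subsequence, we obtain a solution of \eqref{eq:transport} and \eqref{eq:barrier2} for all $j\in\Z$.

The series $w=\sum_jW_j$ converges in $\mathscr S_0'$. At $-\infty$, this follows from the boundedness and the spectra of its terms. At $+\infty$, it follows from $|\iota_{X_j}U_j|\lesssim2^{-j}$. Clearly $dw=0$. Since $|W_j|\lesssim h_j$, and $\Delta_kW_j=0$ unless $2^k\leq4R2^j$, \eqref{eq:hmorrey} gives
\begin{equation*}
2^{ks}\|\Delta_kw\|_{M^{p,\alpha}}\lesssim\sum_{j:\,2^k\leq4R2^j}2^{(k-j)s}b_j.
\end{equation*}
Hence $\|w\|_{\dot N^\alpha_{p,q}}\lesssim\|v\|_{\dot N^\alpha_{p,q}}$. The form $u=v+w=\sum_j(U_{j+1}-U_j)$ satisfies $du=dv$ and $\|u\|_{L^\infty}\leq2$, which completes the proof.
\end{proof}

\subsection{A singularity on an \texorpdfstring{$l$}{l}-plane}

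One example accounts for all the negative assertions of Theorems~\ref{thm:main} and~\ref{thm:morrey}.

\begin{prop}\label{prop:counterexample}
Let $1\leq l\leq n-1$. There is an $l$-form $v$ such that $du=dv$ has no bounded solution, and which belongs to
\begin{enumerate}
\item $\dot N^\alpha_{p,q}$, for all $l\leq\alpha\leq n$, $1\leq p<\infty$ and $q>1$;
\item $\dot B^0_{\infty,q}$, for all $q>1$, and $\dot F^0_{\infty,q}$, for all $q>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $x=(x',x'')\in\R^l\times\R^{n-l}$ and $I=(1,\dots,l)$. Choose a real $\psi\in\mathscr S(\R^{n-l})$ with spectrum in $\{\frac12<|\xi|<2\}$ and $\psi(0)=1$. Set
\begin{equation*}
g(x'')=\sum_{j\geq1}\frac{\psi(2^jx'')}j,\qquad v=g(x'')\,dx_I.
\end{equation*}
The series converges in $L^1(\R^{n-l})$, and $g(x'')=\log\log(1/|x''|)+O(1)$ as $x''\to0$. For every $M$, we have $|v_j(x)|\lesssim(1+|j|)^{-1}(1+2^j|x''|)^{-M}$. Therefore, for every $\theta>0$,
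\begin{equation*}
\int_{B(x,\rho)}|v_j|^\theta\lesssim(1+|j|)^{-\theta}\rho^n\min\big\{1,(2^j\rho)^{l-n}\big\}.
\end{equation*}
Taking $\theta=p$ gives (1), and hence the Besov part of (2). Taking $\theta=q<\infty$ and summing over $2^j\rho\geq1$ gives the remaining part of (2).

Suppose that $u\in L^\infty$ and $du=dv$. Average $u$ over translations by $(h,0)$ with $|h|\leq T$, and let $\bar u$ be a weak-star limit point as $T\to\infty$. Then $\bar u$ is bounded and independent of $x'$, and $d\bar u=dv$. For $i>l$, the coefficient of $dx_i\wedge dx_I$ in $d(\bar u-v)$ is $\partial_i(\bar u_I-g)$. Thus the full gradient of $\bar u_I-g$ vanishes in $\mathscr S_0'$, and $\bar u_I-g$ is a polynomial. This is impossible, since $g$ is not locally bounded.
\end{proof}

This completes the proof of Theorem~\ref{thm:morrey}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $p<\infty$, apply Theorem~\ref{thm:general} with $A=P$. Since $dP=0$, we have $du=dv$. If $v$ is real, replace $u$ by its real part. For $\dot B^0_{\infty,q}$ with $q\leq1$, take $u=v$. Proposition~\ref{prop:counterexample} excludes all other cases.
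\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Constant rank systems}

\begin{cor}\label{cor:rank}
Let $M\in C^\infty(\R^n\setminus\{0\},\mathcal L(V,W))$ be positively homogeneous, of any degree, and of constant rank. Let $Y$ be as in Theorem~\ref{thm:general}, with $Y\not\subset L^\infty$. Then
\begin{equation*}
M(D)[Y]=M(D)[Y\cap L^\infty]
\end{equation*}
if and only if the kernels of the maps $M(\xi)$ together span $V$.
\end{cor}

\begin{proof}
The orthogonal projection $A(\xi)$ onto $\ker M(\xi)$ is a symbol, and $\Id-A=M^\dagger M$, where the pseudoinverse $M^\dagger$ is smooth and homogeneous. Thus $M(D)w=0$ if and only if $w=A(D)w$. Now apply Theorem~\ref{thm:general} and the last paragraph of its proof.
\end{proof}

\begin{cor}\label{cor:div}
Let $n\geq2$ and $1\leq q\leq\infty$. For every $f\in L^{n,q}(\R^n)$, there is a vector field $u$ with $\operatorname{div}u=f$ in the sense of distributions and
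\begin{equation*}
\|u\|_{L^\infty}+\|\nabla u\|_{L^{n,q}}\lesssim\|f\|_{L^{n,q}}.
\end{equation*}
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:general} with $Y=\dot W^1L^{n,q}$, $v=-|D|^{-2}\nabla f$ and $A(\xi)=\Id-\xi\otimes\xi/|\xi|^2$. This gives the conclusions modulo polynomials. A polynomial that is the sum of an $L^{n,q}$ function and first derivatives of bounded functions must vanish, as one sees by testing against $T^{-n}\phi(x/T)$ and letting $T\to\infty$.
\end{proof}

For $f\in L^{n,\infty}$, the existence of a bounded solution follows by duality from the classical embedding $\dot W^{1,1}\subset L^{\frac n{n-1},1}$. The point of Corollary~\ref{cor:div} is that the same solution also has the optimal gradient bound.

\subsection{Dual estimates}

Put $s_r=-n(1-\frac1r)$, and let $\mathscr M$ be the space of finite measures.

\begin{cor}\label{cor:dual}
Let $L:\R^n\setminus\{0\}\to\mathcal L(V,E)$ be a symbol with $\bigcap_\xi\ker L(\xi)=\{0\}$. Let $X$ be one of the spaces
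\begin{gather*}
\dot B^{s_r}_{r,t}\quad(1<r\leq\infty,\ 1\leq t\leq\infty),\qquad
\dot F^{s_r}_{r,t}\quad(1<r,t<\infty),\\
\dot W^{s_r}L^{r,t}\quad(1<r<\infty,\ 1\leq t\leq\infty).
\end{gather*}
Then every finite $V$-valued measure $\mu$ satisfies
\begin{equation*}
\|\mu\|_X\lesssim\|\mu\|_{\mathscr M}+\|L(D)\mu\|_X.
\end{equation*}
\end{cor}

\begin{proof}
Let $Y$ be the critical space of the same kind with $p=r'$ and $q=t'$. The operators $Q_J=\sum_{|j|\leq J}\Delta_j$ are convolutions with kernels that are uniformly bounded in $L^1$. The function $f=Q_J\mu$ is integrable and has compact spectrum away from the origin. It can therefore be paired with any $v\in Y$, and $\|f\|_X$ is comparable to the supremum of $|\langle f,v\rangle|$ over $\|v\|_Y\leq1$. For such $v$, Theorem~\ref{thm:general} with $A=L^*$ gives
\begin{equation*}
|\langle f,v\rangle|\leq|\langle f,u\rangle|+|\langle L(D)f,z\rangle|\lesssim\|f\|_{L^1}+\|L(D)f\|_X\lesssim\|\mu\|_{\mathscr M}+\|L(D)\mu\|_X.
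\end{equation*}
Let $J\to\infty$ and use Fatou's lemma.
\end{proof}

In particular, $\|f\|_X\lesssim\|f\|_{L^1+X}$ whenever $L(D)f=0$. For cocanceling differential operators, Van Schaftingen \cite[Section~9]{VS13} proved this when $X=\dot W^{-1,\frac n{n-1}}$ and raised the question for other Sobolev spaces. When $t=1$ and $L(D)\mu=0$, Corollary~\ref{cor:dual} recovers endpoint inequalities of Hernandez and Spector \cite{HS} and of Stolyarov \cite{Sto22}. It shows that they are stable: the constraint need only hold up to an error in $X$.

\end{document}
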